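# Torus actions of complexity one without a source

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study holomorphic actions of $(\mathbb C^*)^{n-1}$ with isolated fixed points on compact complex $n$-folds for which Frankel's theorem fails, that is, no fixed point is a source. We prove that every such manifold is fibred over a curve by orbit closures. The connected components of the weight graphs of these actions are exactly the dual graphs of periodic fans. For threefolds, and for weights in general position in any dimension, this gives the complete list of weight graphs, and the general fibre is a complex torus. In these cases there are at least $(n-1)!$ fixed points. For every $n\ge3$ the bound is attained by a manifold with trivial canonical bundle.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n$. A holomorphic action of $T=(\mathbb C^*)^{n-1}$ on $X$ has *complexity one* if the compact torus $T_c\subset T$ acts faithfully. A fixed point is a *source* if some one-parameter subgroup of $T$ has only positive weights on its tangent space. We call $X$ *sourceless* if the action has complexity one, the set $X^T$ is finite and nonempty, and none of its points is a source.

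Sources are the starting point of the study of torus actions by cell decompositions. They exist on projective manifolds [BB], and on Kähler manifolds as soon as $X^T$ is finite and nonempty [Fr]. For a torus of rank $n$ no Kähler assumption is needed: Ishida and Karshon proved that a fixed point forces $X$ to be a toric variety [IK]. This leaves the question whether a source must exist in complexity one and, if not, what the exceptions are.

### 1.1. Threefolds

The smallest case of the question concerns two fixed points. A holomorphic vector field with exactly two zeros, both simple, can exist only in dimensions one and three [Ko]. In dimension three the eigenvalues are modelled on the almost complex sphere $G_2/SU(3)$, which has no source. Whether a complex manifold has these fixed point data was left open in [Ja].

On a sourceless manifold each tangent weight at a fixed point belongs to an invariant rational curve through two fixed points (Subsection 2.1). These curves, labelled by their weights, form the *weight graph* $\Gamma(X)$, also known as the GKM graph.

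A *periodic fan* $(\Sigma,\Lambda)$ is a smooth fan over a polyhedral decomposition of $\mathbb R^{n-1}$ which is invariant under a lattice $\Lambda$ of rank at least two. Its dual graph modulo $\Lambda$ is denoted $\Gamma(\Sigma,\Lambda)$. The precise definitions are in Subsection 2.2.

**Theorem 1.1.** *Every sourceless threefold is fibred over a curve, with general fibre a compact complex torus. The weight graphs of sourceless threefolds are exactly the nonempty finite disjoint unions of graphs $\Gamma(\Sigma,\Lambda)$ of periodic fans over $\mathbb R^2$.*

### 1.2. Sourceless manifolds of any dimension

Our main results are a structure theorem and its converse. The weights of $X$ are *in general position* if at each fixed point any $n-1$ of them are linearly independent.

**Theorem 1.2.** *Let $X$ be sourceless.*

1. *Every connected component of $\Gamma(X)$ is the graph of a periodic fan.*
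2. *There is a $T$-invariant holomorphic map $\pi\colon X\to B$ onto a smooth curve whose general fibre is an orbit closure.*
3. *If the weights are in general position, then the lattices in (1) have rank $n-1$ and the general fibre of $\pi$ is a compact complex torus.*

**Theorem 1.3.** *Let $(\Sigma_1,\Lambda_1),\dots,(\Sigma_k,\Lambda_k)$, with $k\ge1$, be periodic fans. Assume that they have the same cones of height zero and that the $\Lambda_i$ have the same real span. (This is automatic if $k=1$ or if all $\Lambda_i$ have rank $n-1$.) Then for every compact Riemann surface $B$ there is a sourceless $X$ with an invariant map $\pi\colon X\to B$ with connected fibres, such that*
$$\Gamma(X)=\Gamma(\Sigma_1,\Lambda_1)\sqcup\dots\sqcup\Gamma(\Sigma_k,\Lambda_k).$$
*If the $\Lambda_i$ have rank $n-1$ and all vertices of the decompositions are integral, one can take $K_X\simeq\pi^*K_B$.*

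**Corollary 1.4.** *Let $n\ge3$.*

1. *A sourceless $n$-fold with weights in general position has at least $(n-1)!$ fixed points.*
2. *Equality is attained by a manifold with trivial canonical bundle, and by one of Kodaira dimension one.*
3. *For all $\alpha,\beta\in\mathbb C$ with $\alpha\beta(\alpha+\beta)\ne0$ there is a compact complex threefold with trivial canonical bundle and a holomorphic vector field with exactly two zeros, at which the eigenvalues are $\pm(\alpha,\beta,-\alpha-\beta)$.*

### 1.3. Degenerations of complex tori

Periodic fans come from Mumford's degenerations of abelian varieties [Mu]. The closest earlier construction is the complex structure on $S^6$ of [AC], see also [En, Ya]. There an unpolarised family of two-dimensional tori is completed by a Mumford fibre for the fan of Example 2.3. As far as we know, these works do not produce actions of complexity one.

To keep the whole torus acting we need a matrix of meromorphic functions $q_{ij}$ on $B$ such that $\det(\log|q_{ij}|)$ never vanishes. At a pole of the $q_{ij}$ the matrix of orders is not positive, so the polarised theory does not apply. We split the unwanted degenerations into degenerations of rank one, which carry no fixed points.

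### 1.4. Contents and outline of the proof

Section 2 introduces periodic fans. In Section 3 we attach a polyhedron to each fixed point and glue the polyhedra into a flat manifold. Its fundamental group is abelian of rank at least two. This forces the holonomy of the orbit foliation to be finite, and the fibration follows. Section 4 constructs the period matrices and the corresponding quotients. The statements above are deduced in Section 5.

### 1.5. Notation

- $r=n-1$, and $N\simeq\mathbb Z^r$ is the lattice of one-parameter subgroups of $T$.
- $s^\lambda\in T$ is the value of $\lambda\in N$ at $s\in\mathbb C^*$, and $\log|\cdot|\colon T\to N_{\mathbb R}$ is the usual map.
- $\widetilde N=N\oplus\mathbb Z$. The last coordinate is the *height*, and we identify $N_{\mathbb R}$ with the slice at height one.
- The *shear* by $\lambda\in N$ is the map $(v,h)\mapsto(v+h\lambda,h)$.

## 2. Torus actions and periodic fans

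### 2.1. The relation between the weights

Suppose the action has complexity one and $X^T$ is finite and nonempty. By faithfulness the weights $\alpha_1,\dots,\alpha_n$ at a fixed point generate the character lattice. They therefore identify $N$ with $\{y\in\mathbb Z^n: m\cdot y=0\}$ for a primitive vector $m\in\mathbb Z^n$, unique up to sign. We call $m$ the *relation* at that point. The point is a source exactly when $m$ has entries of both signs.

**Lemma 2.1.** *$X$ is sourceless if and only if $\chi(\mathcal O_X)=0$. In that case every relation can be taken nonnegative, and it has at least three positive entries.*

*Proof.* Let $\xi\in N$ be general, so that it has the same fixed points as $T$, and let $w_{p,i}$ be its weights. By the holomorphic Lefschetz formula [AB], the function
$$\sum_{p}\prod_i\frac1{1-t^{-w_{p,i}}}\tag{2.1}$$
is a Laurent polynomial with value $\chi(\mathcal O_X)$ at $t=1$. It is bounded at $0$ and $\infty$, hence constant. Letting $t\to\infty$, we see that $\chi(\mathcal O_X)$ counts the points at which all $w_{p,i}$ are positive. This proves the equivalence.

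Now let $X$ be sourceless, so that we may take $m\ge0$ at every point. No weight is zero, so $m$ has at least two positive entries. Suppose that at $p$ only $m_1,m_2$ are positive. The component $Z$ through $p$ of the fixed locus of $(\ker\alpha_1)^\circ$ is then a compact surface.

The function (2.1) for $Z$ has no double pole at $t=1$. Hence $\sum_{q\in Z^T}1/(w_{q,1}w_{q,2})=0$, where the weights are those along $Z$. The term of $p$ is negative, so at some $q$ the two weights along $Z$ are positively proportional. The relation at $q$ then has entries of both signs, a contradiction. ∎

In particular, the weights at a fixed point of a sourceless manifold are pairwise independent. The component through $p$ of the fixed locus of $(\ker\alpha_i)^\circ$ is thus a compact curve with a nontrivial $\mathbb C^*$-action and a fixed point. It is a $\mathbb P^1$ containing exactly one more fixed point. These curves are the edges of $\Gamma(X)$.

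### 2.2. Periodic fans

Let $\Lambda\subset N$ be a subgroup of rank $\rho\ge2$. Consider a locally finite, face-to-face, $\Lambda$-invariant decomposition of $N_{\mathbb R}$ into convex polyhedra, with finitely many cells modulo $\Lambda$. Assume that each maximal cell is the slice of a cone generated by a basis of $\widetilde N$ whose vectors have nonnegative height. Let $\Sigma$ consist of these cones and their faces. We call $(\Sigma,\Lambda)$ a *periodic fan*, and write $\Sigma^0$ for its finite set of cones of height zero.

The vertices and edges of $\Gamma(\Sigma,\Lambda)$ are the maximal cells and their facets, modulo $\Lambda$. The labels at a vertex are the restrictions to $N$ of the dual basis of the corresponding cone.

**Lemma 2.2.** *$\Sigma$ is a fan, and the projection $|\Sigma^0|\to N_{\mathbb R}/\Lambda_{\mathbb R}$ is bijective.*

*Proof.* For a generator $e$ of height zero define $y_e\colon N_{\mathbb R}\to\mathbb R$ as follows. On a cell whose cone has $e$ as a generator it is the coordinate along $e$, and on other cells it is zero. This function is well defined, Lipschitz and $\Lambda$-invariant.

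Let $v$ be a vector of height zero in a maximal cone, and let $x$ be a vertex of the corresponding cell. Let $v_e$ be the coefficient of $e$ in $v$, taken to be zero if $e$ is not a generator of that cone. Then $y_e(x+av)=av_e$ for $a\ge0$, so
$$v_e=\lim_{a\to\infty}y_e(av)/a .$$
The right side does not depend on the cone, and it depends on $v$ only modulo $\Lambda_{\mathbb R}$. Hence cones of height zero meet along common faces, and the projection is injective. Two cones whose slices meet intersect in the cone of their common cell. So $\Sigma$ is a fan.

Finitely many cells cover $N_{\mathbb R}/\Lambda_{\mathbb R}$, and each is the sum of a compact set and a cone of $\Sigma^0$. The image of $|\Sigma^0|$ is therefore a closed cone within bounded distance of every point, so it is the whole space. ∎

We write $X_\Sigma$ for the toric manifold of $\Sigma$, with open torus $T\times\mathbb C^*$, and $s\colon X_\Sigma\to\mathbb C$ for the character given by the height.

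**Example 2.3.** The simplices $\{0\le y_{\sigma(1)}\le\dots\le y_{\sigma(r)}\le1\}$, for $\sigma\in S_r$, and their integral translates give a periodic fan with $\Lambda=N$. Its graph has $r!$ vertices. For $r=2$ the labels are $\pm(y_1,\,y_2-y_1,\,-y_2)$.

## 3. The structure of sourceless manifolds

In this section $X$ is sourceless and all relations are nonnegative.

### 3.1. Charts and transition maps

At a fixed point $p$ with relation $m$ we have $T=\{x\in(\mathbb C^*)^n:x^m=1\}$. Put $s=x^m$ and $V_p=\{x\in\mathbb C^n:|s|<1\}$. By Lemma 2.1, $s$ vanishes on all coordinate axes and all coordinate $2$-planes. We enlarge a linearising chart by means of the action, as in [IK].

**Lemma 3.1.** *There is a $T$-equivariant local biholomorphism $\varphi_p\colon V_p\to X$ with $\varphi_p(0)=p$.*

*Proof.* Take a $T_c$-equivariant chart $\varphi$ defined on the unit polydisc $D$. We have $T\cdot D=V_p$. For $x\in V_p$ the set $\{t\in T:tx\in D\}$ is the preimage of a convex set under $\log|\cdot|$, so it is connected. Since $\varphi$ intertwines the holomorphic vector fields of the action, $t^{-1}\varphi(tx)$ is constant on this set. Its value is $\varphi_p(x)$. ∎

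**Lemma 3.2.** *Let $q$ be the other end of the edge tangent to the $x_n$-axis at $p$. After renumbering the coordinates $x'$ at $q$, there is an equivariant map $\psi$ of the form*
$$x_i'=x_ix_n^{-a_i}g_i(s)\quad(i<n),\qquad x_n'=x_n^{-1}g_n(s),$$
*with $a_i\in\mathbb Z$ and $g_i$ holomorphic units near $0$, such that $\varphi_q\psi=\varphi_p$ on $\{x_n\ne0,\ |s|<\varepsilon\}$ for some $\varepsilon>0$. The linear map*
$$y_i'=y_i-a_iy_n\quad(i<n),\qquad y_n'=-y_n\tag{3.1}$$
*is the identity on $N$ and satisfies $m'\cdot y'=m\cdot y$, where $m'$ is the relation at $q$.*

*Proof.* The two charts map the last axes isomorphically onto the edge with $q$, respectively $p$, removed. Being local biholomorphisms, they are injective near compact subsets of these axes. So $\psi=\varphi_q^{-1}\varphi_p$ is a $T_c$-equivariant biholomorphism near the circle $x_1=\dots=x_{n-1}=0$, $|x_n|=1$.

Expand $x_j'$ in a Laurent series there. Monomials of equal weight differ by powers of $s$, and $m_i>0$ for some $i<n$. Thus $x_j'$ is a monomial times a unit in $s$.

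On the axis $x_n'$ is a multiple of $x_n^{-1}$. The other $x_j'$ vanish on the axis and have independent differentials. This determines the monomials as stated, and the identity $\varphi_q\psi=\varphi_p$ extends by analytic continuation.

Comparing weights shows that (3.1) is the identity on $N$. Hence $m'\cdot y'=\pm\, m\cdot y$, and the sign is positive because $m_i'=\pm m_i$ for $i<n$. ∎

### 3.2. The flat manifold

To each fixed point attach the polyhedron
$$\sigma_p=\{y\in\mathbb R^n_{\ge0}:m\cdot y=1\}.$$
It lies in an affine space over $N_{\mathbb R}$. Its facet $y_i=0$ corresponds to the $x_i$-axis, and its face $y_i=y_j=0$ corresponds to the $(x_i,x_j)$-plane.

Fix a component of $\Gamma(X)$ and glue its polyhedra along their facets by the maps (3.1). Call the result $K$. The gluing maps are translations, and they place adjacent polyhedra on opposite sides of the common facet. No nonzero translation maps a face onto itself, so the relative interior of each face embeds in $K$.

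**Lemma 3.3.** *The polyhedra around a face of codimension two wind around it exactly once. The composite of the maps $\psi$ along this cycle is the identity.*

*Proof.* The cycle consists of distinct pairs $(p_j,P_j)$, where $P_j\subset V_{p_j}$ is a coordinate plane. Each $P_j$ has an open $T$-orbit, and the transition maps carry these orbits onto each other. So they all have the same image $O\subset X$.

The normal cone of $\sigma_{p_j}$ along the face consists of those $\xi$ on which both weights of $P_j$ are nonnegative. For $\xi$ in its interior and $o\in O$ we have $\lim_{a\to-\infty}\exp(a\xi)\,o=p_j$.

Suppose the winding number is larger than one. Then two of the cones have a common interior point $\xi$, so the two pairs have the same fixed point. The two planes are then different, and together they involve at least three weights. These weights lie in the two-dimensional annihilator of the face, so the relation is supported on them. This is impossible, since the relation is nonnegative and all these weights are positive on $\xi$.

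Let $\gamma$ be the composite around the cycle, starting from $(p,P)$. It satisfies $\varphi_p\gamma=\varphi_p$, and on the open orbit of $P$ it is multiplication by some $t\in T$. Since $\varphi_p$ is injective near $0$, the element $t$ acts trivially on $P$. Thus $\gamma$ has a fixed point. As $\varphi_p$ is a local biholomorphism, $\gamma$ is the identity. ∎

**Proposition 3.4.** *We have $K=N_{\mathbb R}/\Lambda$ with $\Lambda\subset N$, and the lifted polyhedra define a periodic fan $(\Sigma,\Lambda)$. Its graph is the chosen component of $\Gamma(X)$.*

*Proof.* We use the standard argument for Poincaré's polyhedron theorem. The link in $K$ of a face of codimension $c$ maps to the sphere $S^{c-1}$ of normal directions. This map is a homeomorphism for $c=1$, and for $c=2$ by Lemma 3.3. For $c\ge3$ the link is compact and connected, and by induction the map is a local homeomorphism. It is then a covering of a simply connected space, hence a homeomorphism. So $K$ is a manifold with an atlas whose transition maps are translations.

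The gluings preserve the function $\sum_{i:\,m_i=0}y_i$. On $K$ it is Lipschitz and proper, so $K$ is complete. Therefore $K=N_{\mathbb R}/\Lambda$ for a discrete subgroup $\Lambda$, of some rank $\rho$.

By Lemma 2.1, each $\sigma_p$ is a product of a simplex and an orthant of dimension at most $r-2$. Balls of radius $R$ in $K$ thus have volume $O(R^{r-2})$, which gives $\rho\ge2$.

Identify the lattice $\mathbb Z^n$ at one fixed point with $\widetilde N$, so that $m$ is the height. The maps (3.1) transport this identification to all cells of the universal cover. Along a loop they compose to a lattice automorphism fixing $N$ and the height, that is, to a shear by an element of $N$. Hence $\Lambda\subset N$, and the remaining assertions hold by construction. ∎

### 3.3. Finiteness of the holonomy

Keep the base point $p$ used in the last proof. Then $V_p\cap(\mathbb C^*)^n=T\times\{0<|s|<1\}$. The group $\pi_1(K)=\Lambda$ is the fundamental group of the dual graph modulo the cycles of Lemma 3.3. So the transition maps along loops define commuting germs
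$$\gamma_\lambda(t,s)=\bigl(t\,s^\lambda g_\lambda(s),\ f_\lambda(s)\bigr),\qquad\varphi_p\gamma_\lambda=\varphi_p,\qquad\lambda\in\Lambda .$$
Here $g_\lambda$ is a holomorphic germ at $0$ with values in $T$, and $f_\lambda$ is a germ of a biholomorphism fixing $0$.

**Lemma 3.5.** *There is a subgroup $\Lambda_0\subset\Lambda$ of finite index on which $f_\lambda$ is the identity.*

*Proof.* The equality $\gamma_\mu\gamma_\lambda=\gamma_\lambda\gamma_\mu$ gives
$$\Bigl(\frac{f_\lambda(s)}s\Bigr)^{\mu}\,\frac{g_\mu(f_\lambda(s))}{g_\mu(s)}=\Bigl(\frac{f_\mu(s)}s\Bigr)^{\lambda}\,\frac{g_\lambda(f_\mu(s))}{g_\lambda(s)} .\tag{3.2}$$
At $s=0$ this reads $f_\lambda'(0)^\mu=f_\mu'(0)^\lambda$. Given $\lambda\ne0$, choose $\mu$ independent of $\lambda$, which is possible since $\rho\ge2$. Applying a character that vanishes on $\lambda$ but not on $\mu$, we find that $f_\lambda'(0)$ is a root of unity. So the kernel $\Lambda_0$ of $\lambda\mapsto f'_\lambda(0)$ has finite index.

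Let $\lambda,\mu\in\Lambda_0$ be independent, and suppose that $f_\lambda,f_\mu$ are not both the identity. For some $d\ge1$ we then have
$$f_\lambda(s)/s=1+c_\lambda s^d+\cdots,\qquad f_\mu(s)/s=1+c_\mu s^d+\cdots,$$
with $(c_\lambda,c_\mu)\ne(0,0)$. The quotients of the $g$'s in (3.2) are $1+O(s^{d+1})$. Comparing the terms of order $d$ gives $c_\lambda\mu=c_\mu\lambda$, a contradiction. ∎

### 3.4. The fibration

**Proposition 3.6.** *There is an invariant holomorphic map $\pi\colon X\to B$ onto a smooth curve whose general fibre is an orbit closure. If the weights are in general position, this fibre is a compact complex torus.*

*Proof. Step 1: a map from the toric manifold.* Put $W=\{|s|<\varepsilon\}\subset X_\Sigma$. By Lemma 3.5, for small $\varepsilon$ the maps $\gamma_\lambda$ define an action of $\Lambda_0$ on $W$ which preserves $s$.

Along a path from the base cell to another cell, the transition maps compose to the toric coordinates of that cell multiplied by units in $s$. So $\varphi_p$ extends, as a local biholomorphism, to the part of the corresponding toric chart where $|s|$ is small. We do this for representatives of the finitely many cells modulo $\Lambda_0$, and shrink $\varepsilon$. By invariance, $\varphi_p$ extends to a $T$-equivariant and $\Lambda_0$-invariant local biholomorphism $\Phi\colon W\to X$.

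*Step 2: compact invariant hypersurfaces.* The divisor $\{s=0\}$ is a union of compact toric varieties, one for each vertex of the decomposition. There are finitely many of them modulo $\Lambda_0$. Choose a relatively compact open set $U\subset W$ such that $\Lambda_0U$ contains this divisor. For small $c$ we have $\overline U\cap\{s=c\}\subset\Lambda_0U$, so the set
$$H_c=\Phi(\Lambda_0U\cap\{s=c\})=\Phi(\overline U\cap\{s=c\})$$
is compact.

A point of $H_c$ has finitely many preimages in $\overline U\cap\{s=c\}$. Near that point, $H_c$ is the union of the images of the germs of $\{s=c\}$ at these preimages. Thus $H_c$ is an analytic hypersurface. It is tangent to the vector fields of the action, hence invariant. The $H_c$ cover an open set, so $X$ has infinitely many invariant irreducible hypersurfaces.

*Step 3: a first integral.* We follow the argument of Jouanolou and Ghys [Gh]. Let $h_j$ be local equations of these hypersurfaces. Consider global forms which are locally $\sum c_j\,dh_j/h_j$ plus a holomorphic form, for a finitely supported sequence of constants $(c_j)$.

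The obstruction to the existence of such a form with given $(c_j)$ lies in the finite-dimensional space $H^1(X,\Omega^1_X)$. Averaging over $T_c$ makes the form invariant without changing $(c_j)$. Its contractions with the vector fields of the action are holomorphic, hence constant. So all $(c_j)$ in a subspace of finite codimension come from invariant forms which annihilate the orbits.

Choose two such forms whose sequences are nonzero and have disjoint supports. General orbits have codimension one, so the ratio of the two forms is a nonconstant invariant meromorphic function $F$.

*Step 4: $F$ has no indeterminacy.* By invariance, $F\circ\Phi$ is a meromorphic function of $s$. Hence $F$ has no indeterminacy on $\Phi(W)$, and it is constant on each $H_c$.

Resolve the indeterminacy by $X'\to X$, and let $X'\to B$ be the Stein factorisation. Its general fibre is smooth and connected. So for general $c$ a component of $H_c$ is a whole fibre, and this fibre misses the preimage of the indeterminacy locus. But the preimage of a point of indeterminacy would map onto $B$. There are therefore no such points, and we obtain $\pi\colon X\to B$.

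On a general fibre the $r$ vector fields of the action are independent outside a proper analytic subset, so the fibre has a dense orbit. If the weights are in general position, all entries of all relations are positive, and the vector fields are independent along $H_c$ for $c\ne0$. They are then independent along the general fibre, which is thus a compact orbit. ∎

## 4. Construction of sourceless manifolds

### 4.1. Systems of periods

Fix $\rho\ge2$. A *system* on a compact Riemann surface $B$ consists of a real $\rho\times\rho$ matrix $C$ and finitely many pairs $(E_j,f_j)$, $j\in J$. Here $E_j$ is an integer $\rho\times\rho$ matrix of rank one and $f_j$ is a nonconstant meromorphic function on $B$. Put
$$u_j=-\log|f_j|,\qquad Y=C+\sum_ju_jE_j .$$
The *values* of the system are the matrices $Y(b)$ at points $b$ where all $u_j$ are finite.

Since each $E_j$ has rank one, $\det Y$ has degree at most one in each variable $u_j$. Therefore $\det Y/\prod_j(1+|u_j|)$ extends continuously to the cube $[-\infty,\infty]^J$. The system is *admissible* if this extension has no zero on the image of $B$. Explicitly, at each $b\in B$ the coefficient in $\det Y$ of the product of the infinite $u_j$ must be nonzero at the values of the finite ones.

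By compactness, admissibility survives small changes of $C$ and uniformly small changes of the maps $f_j\colon B\to\mathbb P^1$. It is also preserved by pullback, and by moving constant factors of the $f_j$ into $C$.

A system *carries* a subgroup $\Lambda\subset\mathbb Z^\rho$ of finite index at $b$ if there are $\rho$ indices $j$ with $f_j(b)=0$ such that the sum of the corresponding $E_j$ has image $\Lambda$. In the next three lemmas $B=\mathbb P^1$, with coordinate $z$, and all $f_j$ have degree one.

**Lemma 4.1.** *Every $\Lambda$ of finite index is carried by an admissible system with values in $GL^+_\rho(\mathbb R)$.*

*Proof.* We may multiply all matrices on the left by an integer matrix of positive determinant with image $\Lambda$. So assume $\Lambda=\mathbb Z^\rho$. We take the diagonal matrix units as the $E_j$, and all $f_j$ will vanish at $z=0$. By forming block sums, it suffices to treat $\rho=2$ and $\rho=3$.

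For $\rho=2$ take $f_1=f_2=z$ and $C=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Then $\det Y=u_1u_2+1$ with $u_1=u_2$, and the system is admissible.

For $\rho=3$ take $f_1=f_2=z$ and $f_3=z/(z-1)$, with
$$Y=\begin{pmatrix}u_1&2&0\\2&u_2&2\\4&0&u_3+2\end{pmatrix},\qquad\det Y=(u_3+2)u_1u_2+4(2-u_3).$$
Write $u=u_1=u_2$ and $v=u_3$. Since $e^u=|1/z|$ and $e^v=|1-1/z|$, we have $|e^u-e^v|\le1\le e^u+e^v$.

- If $|v|<2$, the determinant is clearly positive.
- If $v\le-2$, then $|u|<1$, so $\det Y\ge(v+2)+4(2-v)>0$.
- If $v\ge2$, then $u\ge v-1$, so $\det Y\ge4(v-1)^2-4(v-2)>0$.

At $z=0,1,\infty$ the relevant coefficients are $1,-4,2$ respectively. ∎

**Lemma 4.2.** *Two admissible systems with a common value can be combined into an admissible system which carries the lattices of both, at distinct points. The new system can be chosen to have a value arbitrarily close to any given value of the second one.*

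*Proof.* Change coordinates so that the first system takes the common value at $0$ and the second takes it at $\infty$. Rescale their functions so that $f_j(0)=1$ and $\tilde f_l(\infty)=1$. The two constant matrices are then equal.

Take this constant matrix, together with all the pairs $(E_j,f_j(z))$ and $(\tilde E_l,\tilde f_l(z/\varepsilon))$. As $\varepsilon\to0$, the first functions tend uniformly to $1$ on $|z|\le\sqrt\varepsilon$, and the second ones do so on $|z|\ge\sqrt\varepsilon$.

Let $I$ and $\tilde I$ be the images of the two systems in their cubes. The new image lies in an arbitrarily small neighbourhood of $(I\times0)\cup(0\times\tilde I)$, so the new system is admissible for small $\varepsilon$. Common zeros within either system persist. The value at $z=\varepsilon w$ tends to the value of the second system at $w$. ∎

**Lemma 4.3.** *Any finite list $\Lambda_1,\dots,\Lambda_k$ of subgroups of finite index is carried, at distinct points, by an admissible system with values in $GL^+_\rho(\mathbb R)$.*

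*Proof.* We use induction on $k$, starting from Lemma 4.1. Let $\Omega$ be the closure in $GL^+_\rho(\mathbb R)$ of the set of values of all such systems for $\Lambda_1,\dots,\Lambda_{k-1}$. We claim that $\Omega$ is open.

Let $P$ and $R$ be integer matrices of sizes $\rho\times2$ and $2\times\rho$. Say that $PR$ is a *move* at $Y_0$ if $RY_0^{-1}P$ has nonreal eigenvalues. In that case
$$\det(Y_0+uPR)=\det Y_0\cdot\det(1+uRY_0^{-1}P)$$
has degree two in $u$ and no real root.

Write $PR=E_1+E_2$, where $E_i$ is the product of the $i$-th column of $P$ and the $i$-th row of $R$. With $C=Y_0$ and $f_1=f_2=z$ we get an admissible system whose values are the matrices $Y_0+uPR$. Being a move is an open condition on $Y_0$. So Lemma 4.2 shows that $Y_0\in\Omega$ implies $Y_0+uPR\in\Omega$ for all real $u$.

The eigenvalue condition defines a nonempty open cone of real pairs $(P,R)$, and its integer points are Zariski dense. A linear form vanishing on all moves at $Y_0$ therefore vanishes on all products $PR$, and is zero. So there is a basis of the space of matrices consisting of moves at $Y_0$. They remain moves near $Y_0$, and applying them in turn shows that $\Omega$ contains a neighbourhood of $Y_0$.

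By connectedness $\Omega=GL_\rho^+(\mathbb R)$. Take a system for $\Lambda_k$ from Lemma 4.1. After a small change of its constant matrix, it shares a value with a system for $\Lambda_1,\dots,\Lambda_{k-1}$. Now apply Lemma 4.2. ∎

**Proposition 4.4.** *On every $B$ there is an admissible system carrying $\Lambda_1,\dots,\Lambda_k$ at distinct points $b_1,\dots,b_k$, such that all zeros and poles of the $f_j$ are simple, and they are pairwise distinct except for the $\rho$ zeros at each $b_i$.*

*Proof.* Pull back the system of Lemma 4.3 by a map $B\to\mathbb P^1$ of degree at least $2g(B)+1$. Choose one preimage $b_i$ of each marked point.

Each $f_j$ is now a quotient of two sections, without common zeros, of a line bundle $L$. Both $L$ and the $L(-b_i)$ are base point free. Replace the sections one after another by general nearby ones, keeping only the conditions $f_j(b_i)=0$ for the $\rho$ indices attached to $b_i$. Each $f_j$ is subject to at most one such condition. By Bertini's theorem the remaining zeros of each section are simple and avoid any given finite set. Admissibility is preserved. ∎

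### 4.2. The quotient

Let $(\Sigma_i,\Lambda_i)$ be as in Theorem 1.3, with common part $\Sigma^0$ of height zero. Let $N'\simeq\mathbb Z^\rho$ be the intersection of $N$ with the common real span of the $\Lambda_i$. Take the system of Proposition 4.4, and regard its matrices as maps from $\mathbb Z^\rho$ to $N'_{\mathbb R}$. For $\ell\in\mathbb Z^\rho$ define a meromorphic map from $B$ to $T$ by
$$Q_\ell=\exp(-C\ell)\prod_jf_j^{E_j\ell},\qquad\text{so that}\qquad-\log|Q_\ell|=Y\ell .$$

For $b\in B$ put $E_b=\sum_j\operatorname{ord}_b(f_j)E_j$. We attach to $b$ a fan $\Sigma_b$ in $\widetilde N_{\mathbb R}$.

- If $b=b_i$, then $E_b$ has image $\Lambda_i$, and $\Sigma_b=\Sigma_i$.
- If $E_b$ has rank one, let $\delta\in N'$ be a primitive vector on the line spanned by its image. The maximal cones are spanned by $(a\delta,1)$, $((a+1)\delta,1)$ and a maximal cone of $\Sigma^0$, for $a\in\mathbb Z$.
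- If $E_b=0$, the maximal cones are spanned by $(0,1)$ and a maximal cone of $\Sigma^0$.

These are fans by Lemma 2.2. Over $s\ne0$ each $X_{\Sigma_b}$ equals $X_{\Sigma^0}\times\mathbb C^*$. Taking $s$ as a local coordinate at $b$, we glue them to a normal Hausdorff complex space $\widetilde X\to B$ with a $T$-action.

The shear by $E_b\ell$ preserves $\Sigma_b$. Hence multiplication by the $Q_\ell$ extends to an action of $\mathbb Z^\rho$ on $\widetilde X$ over $B$, commuting with $T$. The next statement is a version of Mumford's construction [Mu] without a polarisation.

**Proposition 4.5.** *This action is free and properly discontinuous, and the quotient is compact.*

*Proof.* We work over a small closed disc around a point $b$, and put $u=-\log|s|\ge1$.

By Lemma 2.2, each $y\in N_{\mathbb R}$ is uniquely a sum of a point of $|\Sigma^0|$ and a vector $\operatorname{pr}(y)\in N'_{\mathbb R}$. The map $\operatorname{pr}$ is piecewise linear, Lipschitz and positively homogeneous. It commutes with translations by $N'_{\mathbb R}$.

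Let $A_u$ be the automorphism of $N'_{\mathbb R}$ which is multiplication by $u$ on the span $N_b$ of the image of $E_b$, and the identity on a fixed complement. For $t\in T$ and $s\ne0$ put
$$y=-\log|t|,\qquad w(t,s)=A_u^{-1}\operatorname{pr}(y).$$

We claim that a set of such points $(t,s)$ is relatively compact in $\widetilde X$ if and only if $w$ is bounded on it. In a toric variety, relative compactness means that the vectors $(y,u)$ stay within bounded distance of a finite union of cones.

- Suppose $b\ne b_i$. Both conditions then say that $y=v+uz+O(1)$, with $v\in|\Sigma^0|$ and $z$ in a bounded subset of $N_b$.
- Suppose $b=b_i$, so that $w=\operatorname{pr}(y/u)$. The map $\operatorname{pr}$ is bounded on each cell, it commutes with $\Lambda_i$, and there are finitely many cells modulo $\Lambda_i$. Hence $\operatorname{pr}$ is bounded on a subset of $N_{\mathbb R}$ exactly when finitely many cells cover that subset. A bounded change of $y$ causes a bounded change of $w$, and the claim follows.

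An element $\ell$ translates $w$ by $A_u^{-1}Y(s)\ell$. The difference $Y(s)-uE_b$ is continuous at $s=0$, so $A_u^{-1}Y(s)$ has a limit there. The rank of $E_b$ equals the number of $u_j$ that are infinite at $b$. By admissibility, the determinant of the limit is
$$\lim_{s\to0}u^{-\operatorname{rk}E_b}\det Y(s)\ne0 .$$
So the matrices $A_u^{-1}Y(s)$ and their inverses are uniformly bounded.

Let $U$ be a relatively compact open set. If $\ell U$ meets $U$, then the intersection contains a point $(t,s)$ as above, and so $|\ell|$ is bounded. Thus the action is properly discontinuous. It is free because $\mathbb Z^\rho$ has no torsion.

Every point $(t,s)$ can be moved into a fixed set on which $w$ is bounded. The closure of that set is compact, and its image in the quotient over the disc is dense. Hence the quotient over the disc is compact. ∎

## 5. Proofs and concluding remarks

### 5.1. The classification

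*Proof of Theorem 1.2.* Parts (1) and (2) are Propositions 3.4 and 3.6. If the weights are in general position, all polyhedra $\sigma_p$ are compact. Then $K$ is compact and $\Lambda$ has rank $n-1$. The statement about the fibre is again Proposition 3.6. ∎

*Proof of Theorem 1.3.* The compact space $\widetilde X/\mathbb Z^\rho$ has connected fibres over $B$. It is smooth except possibly over points where $E_b$ has rank one. Let $X$ be its canonical resolution [BM]. This is an isomorphism over the smooth locus, and the action of $T$ lifts to it.

For $b\ne b_i$ the cones of $\Sigma_b$ have dimension at most $(r-\rho)+2<n$. So there are no fixed points over $b$, either before or after resolving. Over $b_i$, the fixed points and the invariant curves through them are those of $X_{\Sigma_i}$, taken modulo the action of $\mathbb Z^\rho$. That action moves cones by the shears in $\Lambda_i$. This gives the required weight graph.

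The weights at a fixed point generate the character lattice, so the action has complexity one. The relation is the vector of heights of the generators of the cone. It is nonnegative, so $X$ is sourceless.

Finally, suppose that $\rho=r$ and all vertices are integral. Then $\Sigma^0=\{0\}$, all fans $\Sigma_b$ are smooth, and all their rays have generators of height one. The form
$$d\log t_1\wedge\dots\wedge d\log t_r\wedge ds$$
therefore has no zeros or poles on $\widetilde X$ near the fibre over $b$. It is invariant under multiplication by $Q_\ell(s)$. Hence $K_X\simeq\pi^*K_B$. ∎

*Proof of Theorem 1.1.* For $n=3$ the weights are in general position by Lemma 2.1, and the lattice of every periodic fan has rank $2=n-1$. Now apply Theorems 1.2 and 1.3. ∎

### 5.2. The number of fixed points

*Proof of Corollary 1.4.* (1) Consider one component $\Gamma(\Sigma,\Lambda)$ of the weight graph. The simplex of a point with relation $m$ has volume $1/(r!\,m_1\cdots m_n)$, where $N$ has covolume one. Summing over the component gives
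$$\sum_p\frac1{m_1(p)\cdots m_n(p)}=r!\,[N:\Lambda].$$
Each term is at most one, so the component has at least $r!$ vertices.

(2) Apply Theorem 1.3 to Example 2.3, with $B$ of genus one, respectively of genus at least two. Since $K_X\simeq\pi^*K_B$ and the fibres are connected, $X$ and $B$ have the same plurigenera.

(3) Take $n=3$ and $B$ of genus one in (2), and consider the vector field of $\xi=(\alpha,\alpha+\beta)\in N_{\mathbb C}$. It has the required eigenvalues at the two fixed points.

The isotropy algebra of any other point is zero, or the direction of an edge of the triangulation, or the line spanned by the image of some $E_j$. By the assumption on $\alpha$ and $\beta$, the vector $\xi$ is not parallel to an edge. This also covers the $E_j$ of Lemma 4.1, whose images are the coordinate axes. As $k=1$, no other $E_j$ occur. ∎

### 5.3. Scope of the results

The theorems classify weight graphs, not manifolds up to biholomorphism. In particular, the manifolds of Section 4 have infinite fundamental group, and we do not decide which graphs have simply connected realisations. For $n\ge4$ and weights not in general position, we have determined all possible connected components of $\Gamma(X)$. In that case Theorem 1.3 gives only a sufficient condition for several components to occur together.
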